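\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathrm D}\newcommand{\Id}{\mathrm{Id}}\newcommand{\cn}{\cdot\nabla}
\newcommand{\sG}{\mathsf G}\newcommand{\sS}{\mathsf S}\newcommand{\sF}{\mathsf F}
\newcommand{\sO}{\mathsf O}\newcommand{\sP}{\mathsf P}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

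\title{Sharp H\"older Thresholds for Energy and Cross-Helicity in Ideal MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weak solutions of the ideal MHD equations on $\T^3$ with $v\in C^{\gamma_v}$ and $B\in C^{\gamma_B}$ are known to conserve the energy if $\min(3\gamma_v,\gamma_v+2\gamma_B)>1$, and the cross-helicity if $\min(3\gamma_B,2\gamma_v+\gamma_B)>1$. We prove that both criteria are sharp over the whole range of exponents, apart from the cases of equality. For each pair of exponents we construct a solution, with nowhere vanishing magnetic field and nonzero magnetic helicity, along which each invariant whose inequality is strictly reversed decreases strictly. The proof is a convex integration scheme in which the velocity and the magnetic field play interchangeable roles. It extends the work of Giardi and Sz\'ekelyhidi, which requires $\gamma_v<1/3$ and $\gamma_B<1/2$.
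\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On $\T^3=(\R/2\pi\mathbb Z)^3$, the ideal magnetohydrodynamic (MHD) equations for a velocity $v$, a magnetic field $B$ and a total pressure $p$ are
\begin{equation}\label{MHD}
\begin{cases}
\partial_tv+\ddiv(v\otimes v-B\otimes B)+\nabla p=0,\\
\partial_tB+\curl(B\times v)=0,\\
\ddiv v=\ddiv B=0.
\end{cases}
\end{equation}
A \emph{weak solution} will be a continuous distributional solution. Write $\av{\cdot}$ for the mean over $\T^3$. Smooth solutions conserve the energy, the cross-helicity and, when $\av B=0$, the magnetic helicity:
\[
\cE=\av{|v|^2+|B|^2},\qquad \cH^\times=\av{v\cdot B},\qquad \cH=\av{B\cdot\curl^{-1}B}.
\]
For H\"older exponents $\gamma_v,\gamma_B\in(0,1)$ set
\[
s_\cE=\min(3\gamma_v,\ \gamma_v+2\gamma_B),\qquad s_\times=\min(3\gamma_B,\ 2\gamma_v+\gamma_B).
\]
A weak solution with $v\in C^{\gamma_v}$ and $B\in C^{\gamma_B}$ conserves $\cE$ if $s_\cE>1$, and $\cH^\times$ if $s_\times>1$. We prove the converse statements.

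\begin{theorem}[Main Theorem]\label{main}
Let $\gamma_v,\gamma_B\in(0,1)$ with $\min(s_\cE,s_\times)<1$. There is a weak solution of \eqref{MHD} with
\[
v\in C^{\gamma_v}(\T^3\times[0,1]),\qquad B\in C^{\gamma_B}(\T^3\times[0,1]),
\]
such that $B$ vanishes nowhere, $\av B=0$, $\cH\ne0$, and
\begin{enumerate}
\item[(i)] $\cE$ is strictly decreasing on $[0,1]$ if $s_\cE<1$;
\item[(ii)] $\cH^\times$ is strictly decreasing on $[0,1]$ if $s_\times<1$.
\end{enumerate}
One can take $B$ smooth if $s_\times\ge1$, and $v$ smooth if $s_\cE\ge1$. If $s_\cE<1$, the solution extends to $\T^3\times\R$ with the same regularity.
\end{theorem}

The theorem does not decide whether $\cE$ is conserved when $s_\cE=1$, or $\cH^\times$ when $s_\times=1$. The first case includes the endpoint $C^{1/3}$ problem for the Euler equations. The proof also gives a stationary form of Onsager's theorem.

\begin{corollary}[Steady Euler Flows]\label{steady}
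For every $0<\gamma<1/3$ there are a divergence-free $u\in C^\gamma(\T^3)$, a continuous $p$ and a smooth force $F$ with $\ddiv(u\otimes u)+\nabla p=F$ and $\av{F\cdot u}>0$.
\end{corollary}

\subsection{Context}
The conservation criteria go back to Caflisch, Klapper and Steele \cite{CKS}, who adapted the argument of Constantin, E and Titi \cite{CET}; see also \cite{KL} and \cite[\S1.1]{GS2}. Mollify at scale $\ell$ and put $r(a,b)=(a\otimes b)_\ell-a_\ell\otimes b_\ell$. The time derivative of half the mollified energy is
\[
\big\langle \DD v_\ell:(r(v,v)-r(B,B))+\DD B_\ell:(r(B,v)-r(v,B))\big\rangle=O(\ell^{s_\cE-1}).
\]
Exchanging $\DD v_\ell$ and $\DD B_\ell$ gives the derivative of the mollified cross-helicity, which is $O(\ell^{s_\times-1})$. The same estimate rules out Corollary \ref{steady} for $\gamma>1/3$. Magnetic helicity is conserved by all solutions in $L^3_{x,t}$ \cite{KL}, and hence by all those considered here.

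By Theorem \ref{main}, no further cancellation lowers either threshold. For instance, energy can be dissipated while $v\in C^{9/10}$, and cross-helicity can be dissipated while $v\in C^\infty$.

\subsection{Overview of the Literature}
For the Euler equations, the programme of De Lellis and Sz\'ekelyhidi \cite{DS} led to Isett's proof of the flexible part of Onsager's conjecture \cite{Isett}. Decreasing energy was obtained in \cite{BDSV}, and Giri and Radu \cite{GR} treated two dimensions. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP1} built steady Euler flows with a small H\"older exponent by convex integration.

For MHD, non-conservative solutions with finite energy were constructed in \cite{BBV}, and bounded ones in \cite{FLS1,FLS2}. Miao, Nie and Ye \cite{MNY} reached all exponents below $1/3$ in a symmetry class with $\cH=0$. H\"older solutions with $\cH\neq0$ first appeared in \cite{EPP2}, with exponent $1/200$. Giardi and Sz\'ekelyhidi improved this to all exponents below $1/5$ in \cite{GS1}, and then to all exponents below $1/3$ in \cite{GS2}.

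The closest result to ours is \cite[Theorem 1.2]{GS2}. It gives non-conservation of $\cE$ and $\cH^\times$ when
\[
\gamma_v<\tfrac13,\qquad \gamma_B<\tfrac12,\qquad 2\gamma_v+\gamma_B<1,
\]
together with estimates along field lines, which we do not pursue. Theorem \ref{main} removes the restriction $\gamma_B<1/2$ and adds the region $\gamma_v\ge1/3$, $\gamma_v+2\gamma_B<1$, where the magnetic field is the rougher one. It also covers the regions where just one of $s_\cE,s_\times$ is below $1$, and it replaces non-conservation by strict decrease.

\subsection{Overview of the Construction}
As in \cite{EPP2}, we relax only the momentum equation, and we perturb by volume-preserving diffeomorphisms. From \cite{GS1} we take the generation of these maps by a Lagrangian displacement field (LDF), the charts adapted to both fields, and the division of each step into a Galbrun stage and a Nash stage. As in \cite{GS2}, the two transport derivatives are assigned different costs, and the stress of the smoother field is treated as an error.

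\smallskip\noindent\textbf{Exchanging the Fields.} The induction equation says that $D_t=\partial_t+v\cn$ and $D_B=B\cn$ commute. Exchanging them only changes the sign of the pressure. In \cite{GS1,GS2} the LDF oscillates rapidly along $D_t$, and the velocity increment cancels the stress. We also allow it to oscillate along $D_B$, in which case the magnetic increment does so. Displacements of this second kind were used for steady flows in \cite{EPP1}.

\smallskip\noindent\textbf{Local Separation.} Waves with different directions must not overlap. In \cite{GR}, following \cite{CL}, they are separated by functions of $t$, and the resulting error is removed by solving a nonlocal linearized equation. Field lines have no global parameter that could replace $t$. We use instead products of travelling envelopes, each defined in a single chart, with a hierarchy of frequencies. Since the envelopes also oscillate across the field lines, the linearized equation can be solved, pressure included, by a local expansion.

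\smallskip\noindent\textbf{Gevrey Bounds.} We propagate bounds on all derivatives, with constants $n!^2$. Losing finitely many derivatives then changes the frequency by a constant factor, which the next step absorbs. The fields are never mollified.

\smallskip\noindent\textbf{The Exponents.} When the frequency $\lambda$ grows by a factor $N$, the stress shrinks by about $N^{-2\alpha}$, where $\alpha<1/3$. The gradient of the smoother field grows by the reciprocal factor. The limiting exponents are therefore $\alpha$ and $1-2\alpha$, in either order. If the smoother field generates a translation symmetry, it does not change at all.

\subsection{Subsolutions and Iterative Proposition}\label{ss:iter}
We work in one of two regimes:
\[
(u_1,D_1;u_2,D_2)=\begin{cases}(v,D_t;B,D_B)&\text{(kinetic regime)},\\ (B,D_B;v,D_t)&\text{(magnetic regime)}.\end{cases}
\]
Vector fields act on tensors componentwise. We write $(\DD u)^{ik}=\partial_ku^i$ and $(\ddiv R)^i=\partial_kR^{ik}$. A \emph{subsolution} is a smooth $(v,B,p,R)$ on $\T^3\times\R$, with $R$ symmetric, such that
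\begin{equation}\label{sub}
\cM(u)+\nabla p=\ddiv R+F,\qquad [D_1,D_2]=0,\qquad \ddiv u_j=0,
\end{equation}
where $\cM(u)=D_1u_1-D_2u_2$. The smooth force $F$ stays fixed during the iteration, and it is zero except in one example.

A \emph{frame} is a finite list $\cY$ of smooth vector fields, not necessarily independent. With $\|\cdot\|_0$ the supremum norm on the domain in question, set
\[
|f|_{n}=\max_{Y_1,\dots,Y_n\in\cY}\|Y_1\cdots Y_nf\|_0,\qquad [f]_\cY=\sup_{n\ge0}\frac{|f|_n}{n!^2}.
\]
We write $f\in\sG_\cY(A)$ if $|f|_n\le C^{n+1}n!^2A$ for all $n\ge0$. In formulas, $\sG_\cY(A)$ also denotes an unspecified member of this class. Here and in $\lesssim$, constants may depend on the fixed parameters $\alpha,\eta,M$ below. They do not depend on $n$, on $\lambda$, on the subsolution or on the choice of a chart. A function is \emph{Gevrey} if it lies in $\sG(1)$ for the coordinate frame. The rules for these classes are in Lemma \ref{calc}; we use those for products and derivatives without comment.

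To a frequency $\lambda$, Subsection \ref{ss:par} attaches numbers $\delta,\kappa,\mu_1,\mu_2,d$ and a next frequency $\lambda_+$. A subscript $+$ marks the numbers attached to $\lambda_+$. We write $\mu_v,\mu_B$ for the $\mu_j$ belonging to $v,B$. In terms of the frame
\begin{equation}\label{frame}
\cY=(D_1/\mu_1,\ D_2/\mu_2,\ \partial_1/\lambda,\ \partial_2/\lambda,\ \partial_3/\lambda),
\end{equation}
the iterative assumptions at frequency $\lambda$ are
\begin{subequations}\label{hyp}
\begin{align}
&[u_j]_\cY\le M,\qquad |B|\ge 1/M,\label{hypa}\\
&[\DD u_j]_\cY\le\mu_j,\qquad [R]_\cY\le\delta/\kappa,\qquad \supp R\subset\{|x_3|\le2-4d\}.\label{hypb}
\end{align}
\end{subequations}
We call the subsolution \emph{invariant} if, on the slab $\{|x_3|<2\}$, the field $D_2$ equals $\partial_t$ or $\partial_1$ and $D_2R=0$. Then also $D_2u_1=D_1u_2=0$ on the slab.

\begin{prop}[Iterative Proposition]\label{iter}
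Fix a regime, $M\ge1$, and $\alpha,\eta$ as in Subsection \ref{ss:par}. The following holds for all sufficiently large $\lambda$. Let $(v,B,p,R)$ be a subsolution satisfying \eqref{hyp} with $\av B=0$, and let $E=E(t)$ satisfy $E\ge\delta/4$ and $[E]_\cY\le2\delta$. Then there is a subsolution $(v^+,B^+,p^+,R^+)$, equal to the given one outside the slab, which satisfies \eqref{hypb} at frequency $\lambda_+$ and
\begin{gather}
[u_j^+]_{\cY_+}\le\max(1,\|u_j^+\|_0),\qquad \|p^+-p\|_0\lesssim\delta,\label{out1}\\
\|u_j^+-u_j\|_0+\lambda_+^{-1}\|\nabla_{x,t}(u_j^+-u_j)\|_0\lesssim\mu_j/\lambda,\label{out2}\\
|\cE_+-\cE-E|\le\delta_+/2,\qquad|\partial_t(\cH^\times_+-\cH^\times)|\le\lambda^{-\sigma},\qquad \av{B^+}=0,\qquad \cH_+=\cH.\label{out3}
\end{gather}
If the given subsolution is invariant and $D_2E=0$, then the new one is invariant and $u_2^+=u_2$.
\end{prop}

\subsection{Parameters}\label{ss:par}
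Fix $0<\alpha<1/3$ and put $c=\frac12\min(\alpha,1-3\alpha)$. Fix $0<\eta\le c/2$ and put $\sigma=c\eta/10$. The numbers attached to $\lambda$ are
\begin{gather*}
N=\lambda^\eta,\qquad\lambda_+=N\lambda,\qquad\kappa=N^\sigma,\qquad d=\kappa^{-1/5},\\
\delta=\lambda^{-2\alpha},\qquad\mu_1=\lambda^{1-\alpha}N^\alpha\kappa^4,\qquad\mu_2=\lambda^{2\alpha+6\sigma}.
\end{gather*}
Within one step we use a relative error $\varepsilon$, wave frequencies $\Lambda,\omega$, wave amplitudes $A_j$, and two numbers $g,\vartheta$ that measure the nonlinearity of the two deformations:
\begin{gather*}
\varepsilon=N^{-2\alpha}\kappa^{-4},\qquad\Lambda=\lambda_+/\kappa,\qquad\omega=\varepsilon\Lambda\delta^{1/2},\qquad \mu_j'=\mu_{j,+}/\kappa,\\
A_1=\delta^{1/2},\qquad A_2=\kappa\mu_2\delta^{1/2}/\omega,\qquad g=\lambda^2\delta/\mu_1^2,\qquad\vartheta=\kappa\lambda\delta^{1/2}/\omega.
\end{gather*}

\begin{lemma}[Choice of Parameters]\label{par}
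We have $\kappa^4g=\varepsilon$, $\varepsilon\delta=\kappa^{-4}\delta_+$, $\mu_2\delta=\lambda^{6\sigma}$, and
\begin{gather*}
\kappa\le\mu_2\le\mu_1/N,\qquad\kappa\mu_1\le N^{-c}\omega,\qquad\omega\le\lambda,\qquad
\max(N^{-1},\kappa\lambda/\Lambda,\vartheta^2)\le\varepsilon\le N^{-c},\\
A_j\le\mu_j/\lambda,\qquad A_2\le A_1/N,\qquad \omega\le\Lambda A_1\le\mu_1'\le\Lambda,\qquad\kappa\mu_2\le\Lambda A_2=\mu_2'\le\Lambda.
\end{gather*}
\end{lemma}
\begin{proof}
Substitution gives
\[
\omega=\lambda^{1-\alpha}N^{1-2\alpha}\kappa^{-5},\quad \frac{\kappa\mu_1}\omega=N^{3\alpha-1}\kappa^{10},\quad\frac{\vartheta^2}\varepsilon=N^{6\alpha-2}\kappa^{16},\quad\frac{\kappa\lambda}\Lambda=\frac{\kappa^2}N=\vartheta\varepsilon,
\]
as well as $\Lambda A_2=\mu_2N^{2\alpha}\kappa^5$ and $\mu_{1,+}\ge\lambda_+\lambda^{-\alpha}$. Now use $\kappa^{10}\le N^c$, $\eta\le\alpha$ and $\eta+6\sigma\le2c\le1-3\alpha$. The bounds $\mu_j'\le\Lambda$ are the bounds $\mu_j\le\lambda$ at frequency $\lambda_+$.
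\end{proof}

\section{Galbrun Stage}\label{s:G}
Fix data as in Proposition \ref{iter}. We always take $\lambda$ large, and we use Lemma \ref{par} freely. For $\nu\ge1$ write $\sS_\nu=\sG_{\cY/\nu}$ and $\sS=\sS_1$. On $\sS_\nu$, the derivative $D_j$ costs a factor $\nu\mu_j$ and $\nabla$ costs $\nu\lambda$. Since $[D_j,\partial_i]=-\partial_iu_j\cn$, the frame $\cY/\nu$ is closed in the sense of Lemma \ref{calc}. We also record that
\begin{equation}\label{mean}
\partial_t\av f=\av{D_tf}.
\end{equation}

\subsection{Geometric Constructions}
Let $0\le\chi(x_3)\le1$ be a Gevrey function of $x_3/d$ that equals $1$ for $|x_3|\le2-4d$ and is supported in $|x_3|\le2-3d$. Since $u_j\in\sS(1)$ and $1/d\le\mu_j$, Lemma \ref{calc}(b) gives $\chi\in\sS(1)$. The next lemma is proved in Section \ref{s:chart}.

\begin{lemma}[Adapted Charts]\label{charts}
Let $c_0>0$ be a small absolute constant. There is a locally finite family of cells, each consisting of a cutoff $\beta\ge0$, an open set $U\subset\T^3\times\R$, a vector $\bar B\neq0$ and maps $\Psi:U\to\R^3$, $\tau:U\to\R$, with the following properties.
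\begin{enumerate}
\item[(i)] $\beta\in\sS(1)$, and at every point of $\supp\chi$ some cutoff equals $1$.
\item[(ii)] $\supp\beta$ meets boundedly many supports of cutoffs. The set $U$ contains all of these, together with their spatial neighbourhoods of radius $1/(C\lambda)$.
\item[(iii)] On $U$ we have $\DD\Psi,\nabla\tau\in\sS(1)$, $|\DD\Psi-\Id|\le c_0$, and
\[
D_t\Psi=0,\qquad D_B\Psi=\bar B,\qquad D_1\tau=1,\qquad D_2\tau=0.
\]
\end{enumerate}
In the invariant case one can also arrange that $U$ lies in the slab and $D_2\beta=0$. If $D_2=\partial_1$, the first component of $\Psi$ is then defined only up to additive constants.
\end{lemma}

The last ambiguity is harmless, because only the gradient of that component enters the perturbations.

An \emph{index} $I$ consists of a cell and one of the six vectors $\bar\zeta=(e_i\pm e_l)/\sqrt2$, $i<l$. Objects attached to the cell also carry the subscript $I$. Choose a unit vector $k$ orthogonal to $\bar B$ and $\bar\zeta$, and set
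\[
\phi_I=k\cdot\Psi,\qquad\psi_I=(\bar\zeta\times k)\cdot\Psi,\qquad\zeta_I=\nabla\phi_I\times\nabla\psi_I .
\]
Then $|\zeta_I-\bar\zeta|\le3c_0$, and
\begin{equation}\label{transport}
D_j\phi_I=0,\qquad D_j\psi_I\ \text{is constant},\qquad D_1\tau_I=1,\qquad D_2\tau_I=0.
\end{equation}

\noindent\textbf{Decomposition of the Stress.} Put $m_0=\lceil1/c\rceil$, $m=2m_0+1$, and
\begin{equation}\label{rho}
\rho(t)=\frac{E+\av{\tr R}}{3\av{\chi^{2m}}}.
\end{equation}
By \eqref{mean}, $\rho\in\sS(\delta)$, and clearly $\rho\ge\delta/20$. The six tensors $\bar\zeta\otimes\bar\zeta$ form a basis of the symmetric matrices and have sum $2\Id$. For vectors near the $\bar\zeta$ and a matrix near $\Id$, the coefficients of the matrix in the corresponding basis are therefore analytic and near $1/2$. This fixes $c_0$. Since $|R|/\rho\lesssim1/\kappa$, Lemma \ref{calc}(b) gives functions $h_I\in\sS(\delta^{1/2})$ near $\supp(\chi\beta_I)$, with $h_I\gtrsim\delta^{1/2}$, such that for each cell
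\[
\sum_{I\text{ in the cell}}h_I^2\,\zeta_I\otimes\zeta_I=\Big(\sum_{\text{all cells}}\beta^{2m}\Big)^{-1}(\rho\,\Id-R).
\]
As $\chi=1$ on $\supp R$, it follows that
\begin{equation}\label{dec0}
\sum_I(\chi\beta_I)^{2m}h_I^2\,\zeta_I\otimes\zeta_I=\chi^{2m}\rho\,\Id-R.
\end{equation}

\noindent\textbf{Envelopes.} Write $I\sim J$ if $\supp\beta_I$ meets $\supp\beta_J$. This relation has bounded degree. Hence we can colour the indices with colours $1,\dots,L$, where $L$ is a constant, so that for each $I$ the indices $J\sim I$ have distinct colours. Set
\[
\varrho=\kappa^{1/L},\qquad\kappa_J=\varrho^{\,\mathrm{colour}(J)},\qquad\theta_J=\kappa_J(\lambda\phi_J+\mu_1\tau_J).
\]
Since $\mu_1\le\lambda/\kappa$, on $U_J$ we have
\begin{equation}\label{phaseJ}
D_1\theta_J=\kappa_J\mu_1,\qquad D_2\theta_J=0,\qquad\nabla\theta_J\in\sS(\kappa_J\lambda),\qquad|\nabla\theta_J|\ge\kappa_J\lambda/2.
\end{equation}
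Take $2\pi$-periodic Gevrey functions $f_\pm\ge0$ with disjoint supports such that $f_\pm^{2m}$ have mean $1$, and define
\[
b_I=\chi\beta_I\,f_+(\theta_I)\prod_{J\sim I,\ J\ne I}f_-(\theta_J)\in\sS_\kappa(1).
\]
If $I\sim J$ and $I\ne J$, then $b_I$ contains the factor $f_+(\theta_I)$ and $b_J$ contains $f_-(\theta_I)$. Thus \emph{the $b_I$ have pairwise disjoint supports}. Define $Q$ by
\begin{equation}\label{dec}
\sum_Ib_I^{2m}h_I^2\,\zeta_I\otimes\zeta_I=\chi^{2m}\rho\,\Id-R+Q.
\end{equation}
The Nash stage will produce the left side. The present stage removes $\ddiv Q$.

\subsection{Galbrun LDF}
An \emph{oscillation of size $A$} for a pair $I\sim J$ is a function $f(\theta_J)a$, where $f$ is $2\pi$-periodic and Gevrey with zero mean, and $a\in\sS_{\kappa_J/\varrho}(A)$ is supported in $\supp(\chi\beta_I)$. Let $\sO(A)$ consist of the sums of such functions with boundedly many terms for each pair. Then $\sO(A)\subset\sS_\kappa(A)$, and $\sO(A)$ is stable under multiplication by $\sS(1)$. For $Y\in\cY$, the two terms of
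\begin{equation}\label{leib}
Y(f(\theta_J)a)=f'(\theta_J)(Y\theta_J)a+f(\theta_J)Ya
\end{equation}
are oscillations of sizes $\kappa_JA$ and $\kappa_JA/\varrho$.

We have $Q\in\sO(\delta)$. To see this, subtract \eqref{dec0} from \eqref{dec}, list the factors $f_\pm^{2m}(\theta_J)$ of $b_I^{2m}$ as $q_1,q_2,\dots$ by increasing colour, and use $\prod_iq_i-1=\sum_i(q_i-1)\prod_{l<i}q_l$.

Let $f^{[n]}$ denote the $n$-th periodic primitive of $f$ with zero mean, and put $n_J=\nabla\theta_J/|\nabla\theta_J|^2$. The function $f(\theta_J)a$ has the same spatial mean as $-f^{[1]}(\theta_J)\ddiv(a\,n_J)$, which is an oscillation of size $A/\varrho$. Since $\varrho$ is a fixed power of $\lambda$, a fixed number of repetitions, together with \eqref{mean}, gives
\begin{equation}\label{Omean}
|\av q|+|\partial_t\av q|\lesssim\lambda^{-10}A\qquad\text{for }q\in\sO(A).
\end{equation}

With the notation of Lemma \ref{deform} and $\xi=\curl\Theta$, the linearization of $D_1u_1$ is
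\[
\mathbb L\xi:=\ddiv\cT_1\cL_1\Theta=D_1^2\xi-\big(D_1\DD u_1+(\DD u_1)^2\big)\xi .
\]
This follows by inserting $w=D_1\xi-\xi\cn u_1$ into $D_1w+w\cn u_1$. The matrix in parentheses lies in $\sS(\mu_1^2)$.

\begin{lemma}[Local Solution of the Galbrun Equation]\label{wkb}
There are $\Theta\in\sO(g/\lambda^2)$ and $\pi\in\sO(\delta)$ such that
$\mathbb L\curl\Theta+\nabla\pi+\ddiv Q\in\sO(\varepsilon\delta)$.
\end{lemma}
\begin{proof}
Given a vector-valued oscillation $f(\theta_J)a$ of size $A$, put
\[
\Theta'=(\kappa_J\mu_1)^{-2}f^{[3]}(\theta_J)\,a\times n_J,\qquad\pi'=f^{[1]}(\theta_J)\,a\cdot n_J .
\]
These are oscillations of sizes $A/(\kappa_J^3\mu_1^2\lambda)$ and $A/(\kappa_J\lambda)$. By \eqref{phaseJ}, the terms of $D_1^2\curl\Theta'+\nabla\pi'$ in which every derivative falls on the periodic profile add up to
\[
f(\theta_J)\big(\nabla\theta_J\times(a\times n_J)+(a\cdot n_J)\nabla\theta_J\big)=f(\theta_J)a.
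\]
By \eqref{leib} the other terms are oscillations of size $A/\varrho$. The zeroth-order part of $\mathbb L$ contributes oscillations of size $A/\kappa_J^2\le A/\varrho$.

The terms of $-\ddiv Q$ have size $\kappa_J\lambda\delta$. Apply the construction to them, then to the negatives of the errors, and so on. After a fixed number of rounds the errors have size $\varepsilon\delta$. Summing the corrections proves the lemma, since $\delta/\mu_1^2=g/\lambda^2$.
\end{proof}

\subsection{Checkpoint}
Deform $(u_j,D_j)$ by Lemma \ref{deform} with this $\Theta$. Call the result $(\tilde u_j,\tilde D_j)$ and the flow $X_s$. Put $(\tilde\phi_I,\tilde\psi_I,\tilde\tau_I)=(\phi_I,\psi_I,\tau_I)\circ X_{-1}$ and $\tilde\zeta_I=\nabla\tilde\phi_I\times\nabla\tilde\psi_I$.

\begin{prop}[Galbrun Stage]\label{check}
The following statements hold.
\begin{enumerate}
\item[(i)] $\tilde u_j-u_j\in\sS_\kappa(\mu_j/\lambda)$ and $\DD\tilde u_j\in\sS_\kappa(\mu_j)$. In particular, $\tilde D_j/(\kappa\mu_j)$ is a combination of the fields in $\cY/\kappa$ with coefficients in $\sS_\kappa(1)$.
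\item[(ii)] Near $\supp\beta_I$, the functions $\tilde\phi_I,\tilde\psi_I,\tilde\tau_I$ satisfy \eqref{transport} with $\tilde D_j$ in place of $D_j$. Their gradients differ from those of $\phi_I,\psi_I,\tau_I$ by $\sS_\kappa(\varepsilon)$.
\item[(iii)] $\cM(\tilde u)-\cM(u)=-\nabla\pi-\ddiv Q+\ddiv T^g+W^g$, with $T^g,W^g\in\sS_\kappa(\varepsilon\delta)$ supported in $\supp\chi$.
\item[(iv)] $|\tilde\cE-\cE|\lesssim\varepsilon\delta$ and $|\partial_t(\tilde\cH^\times-\cH^\times)|\lesssim\kappa\varepsilon\mu_2\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
We have $\xi=\curl\Theta\in\sS_\kappa(\kappa g/\lambda)$. Thus Lemma \ref{calc}(d) applies to the frame $\cY/\kappa$ with small parameter $\kappa^2g$. Since $X_s-\mathrm{id}=\int_0^s\xi\circ X_{s'}\,ds'$, we get for $|s|\le1$
\[
\DD X_s-\Id\in\sS_\kappa(\kappa^2g),\qquad f\circ X_s-f\in\sS_\kappa(\kappa^2gA)\quad\text{for }f\in\sS_\kappa(A).
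\]
Points move by $o(1/\lambda)$, so trajectories starting near $\supp\beta_I$ stay in $U_I$. This proves (ii). Formula \eqref{P} gives, with $w_j=\tilde u_j-u_j=\curl P_j$,
\[
\cL_j\Theta\in\sO(\kappa g\mu_j/\lambda^2),\qquad P_j-\cL_j\Theta\in\sS_\kappa(\kappa^3g^2\mu_j/\lambda^2),\qquad w_j\in\sS_\kappa(\kappa^2g\mu_j/\lambda).
\]
This proves (i), as $\kappa^3g\le1$.

For (iii), use \eqref{mom} and Lemma \ref{wkb}. What remains is the divergence of
\[
T^g=\big[\cT_1(P_1-\cL_1\Theta)+w_1\otimes w_1\big]-\big[\cT_2P_2+w_2\otimes w_2\big].
\]
In $\sS_\kappa$, the first bracket has size $\kappa^4g^2\mu_1^2/\lambda^2=\varepsilon\delta$. The second has size $\kappa^2g\mu_2^2/\lambda^2\le\kappa^2\delta/N^2\le\varepsilon\delta$.

For (iv), use \eqref{inv}. The terms $\curl u_i\cdot\cL_j\Theta$ lie in $\sO(1)$ and are covered by \eqref{Omean}. All other terms lie in $\sS_\kappa(\varepsilon\delta\mu_i\mu_j/\mu_1^2)$. By \eqref{mean}, a time derivative of their means costs at most $\kappa\mu_1$.
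\end{proof}

\section{Nash Stage}\label{s:N}
We place one wave in each set $\supp b_I$. These sets are disjoint and form a locally finite family, so the waves do not interact. We work in a neighbourhood of one set that avoids the others, and drop the index $I$.

\subsection{Amplitudes}
A wave of amplitude $a$ will produce the mean stress $(a^2+\omega^{-2}(\tilde D_1a)^2)\tilde\zeta\otimes\tilde\zeta$. The second term is too large to discard when $\alpha>1/4$. We absorb it by a finite iteration, in the spirit of \cite{Kallen}; higher-order corrections of the amplitudes also enter \cite{GS2}. The high power of $b$ in \eqref{dec} allows us to do this up to the edge of the support.

\begin{lemma}[Corrected Amplitude]\label{amp}
There is $a\in\sS_\kappa(\delta^{1/2})$, supported in $\supp b$, with
$a^2+\omega^{-2}(\tilde D_1a)^2=b^{2m}h^2+\sS_\kappa(\varepsilon\delta)$.
\end{lemma}
\begin{proof}
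Put $\partial=\tilde D_1/(\kappa\mu_1)$ and $r=\kappa\mu_1/\omega\le N^{-c}$. We look for $a=\sum_{i=0}^{m_0}r^{2i}b^{m-2i}a_i$ with $a_0=h$. We have $\partial(b^{m-2i}a_i)=b^{m-2i-1}a_i'$, where $a_i'=(m-2i)a_i\partial b+b\,\partial a_i$. The coefficient of $r^{2l}$ in $a^2+r^2(\partial a)^2$ is therefore
\[
b^{2m-2l}\Big(\sum_{i+k=l}a_ia_k+\sum_{i+k=l-1}a_i'a_k'\Big).
\]
For $l=1,\dots,m_0$ in turn, choose $a_l$ so that the bracket vanishes. This only requires division by $2h\gtrsim\delta^{1/2}$, so $a_l\in\sS_\kappa(\delta^{1/2})$. The terms with $m_0<l\le m$ lie in $\sS_\kappa(r^{2m_0}\delta)$, and $r^{2m_0}\le N^{-1}\le\varepsilon$.
\end{proof}

\subsection{Nash LDF}
Define the phase and the fast frame by
\[
\theta=\Lambda\tilde\phi+\omega\tilde\tau,\qquad
\cZ=\Big(\frac{\tilde D_1}\omega,\ \frac{\tilde D_2}{\kappa\mu_2},\ \frac{\tilde\zeta\cn}{\kappa\lambda},\ \frac{\partial_1}\Lambda,\ \frac{\partial_2}\Lambda,\ \frac{\partial_3}\Lambda\Big),
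\]
and write $\sF=\sG_\cZ$. By Proposition \ref{check}(i) and Lemma \ref{calc}(c), the fields of $\cZ$ preserve $\sS_\kappa(A)$, and $\sS_\kappa(A)\subset\sF(A)$.

The field $\tilde\zeta=\curl(\tilde\phi\nabla\tilde\psi)$ is divergence free, and it commutes with both $\tilde D_j$ by \eqref{lie}. The brackets involving $\partial_i/\Lambda$ are controlled by $\DD\tilde u_j\in\sS_\kappa(\mu_j)$ and $\DD\tilde\zeta\in\sS_\kappa(\kappa\lambda)$. Hence $\cZ$ is closed. Moreover, since $\omega\le\lambda$,
\begin{equation}\label{phase}
\tilde D_1\theta=\omega,\qquad\tilde D_2\theta=0,\qquad\nabla\theta=\Lambda\nabla\tilde\phi+\sS_\kappa(\lambda),\qquad\tilde\zeta\cn\theta\in\sS_\kappa(\lambda).
\end{equation}
Thus $Z\theta\in\sS_\kappa(1)$ for every $Z\in\cZ$, and $|\nabla\theta|\ge\Lambda/2$.

Let $\sP(A)$ be the class of trigonometric polynomials $\sum_lq_le^{il\theta}$ of bounded degree whose coefficients $q_l\in\sS_\kappa(A)$ are supported in $\supp b$. We call such a polynomial odd or even if only odd or only even $l$ occur. We write $\partial_\theta$ for multiplication of each $q_l$ by $il$. Then $\sP(A)\subset\sF(A)$, and each $Z\in\cZ$ maps $\sP(A)$ to itself, harmonic by harmonic.

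For $l\ne0$ and $n_\theta=\nabla\theta/(il|\nabla\theta|^2)$ we have $q_le^{il\theta}=\ddiv(q_ln_\theta e^{il\theta})-e^{il\theta}\ddiv(q_ln_\theta)$. The last term is smaller than the original by $\kappa\lambda/\Lambda\le N^{-c}$. Repeating this a fixed number of times gives
\begin{equation}\label{nonstat}
q_le^{il\theta}=\ddiv\sF(A/\Lambda)+\sF(\lambda^{-10}A).
\end{equation}
Here, and in the rest of this section, all remainders are supported in $\supp b$.

Now deform $(\tilde u_j,\tilde D_j)$ by Lemma \ref{deform}, with potential the sum over all indices of
\[
\Theta=H\nabla\tilde\psi,\qquad H=\frac{\sqrt2}{\omega\Lambda}\,a\cos\theta .
\]
Call the result $u_j^+=\tilde u_j+w_j$. In this section $\xi,X_s,P_j,w_j,\cT_j$ refer to this deformation.

\begin{lemma}[Estimates on the Perturbation]\label{pert}
We have $P_j\in\sF(A_j/\Lambda)$ and
\[
w_j=(y_j+z_j)\tilde\zeta+\sF(\varepsilon A_j),
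\]
where $y_j\in\sP(A_j)$ is odd, $z_j\in\sP(\vartheta A_j)$ is even, and $y_1=-\sqrt2\big(a\cos\theta+\omega^{-1}(\tilde D_1a)\sin\theta\big)$.
\end{lemma}
\begin{proof}
By \eqref{phase}, every $q\in\sP(A)$ satisfies
\begin{equation}\label{cross}
\nabla q\times\nabla\tilde\psi=\Lambda(\partial_\theta q)\tilde\zeta+\sP(\kappa\lambda A),
\end{equation}
and the remainder contains only harmonics present in $q$. Taking $q=H$ shows that $\xi\cn$ is a combination of the fields of $\cZ$ with odd coefficients in $\sP(\vartheta)$. So Lemma \ref{calc}(d) applies in the frame $\cZ$ with small parameter $\vartheta$, even though $\DD\xi$ is large.

By Lemma \ref{deform}, $P_j=H_j\nabla\tilde\psi$ with
\[
H_j=\int_0^1(\tilde D_jH)\circ X_{-s}\,ds=\tilde D_jH-\tfrac12\,\xi\cn\tilde D_jH+\sF(\vartheta^2A_j/\Lambda).
\]
The first term on the right is odd and lies in $\sP(A_j/\Lambda)$. The second is even and lies in $\sP(\vartheta A_j/\Lambda)$. Let $y_j$ and $z_j$ be their images under $\Lambda\partial_\theta$. The claim follows from $w_j=\nabla H_j\times\nabla\tilde\psi$ and \eqref{cross}, since $\kappa\lambda/\Lambda\le\varepsilon$ and $\vartheta^2\le\varepsilon$.
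\end{proof}

\subsection{Reynolds Stress and Invariants}

\begin{prop}[Nash Stage]\label{nash}
There are $T^p,W^p$, supported in $\bigcup_I\supp b_I$ and of class $\sF(\varepsilon\delta)$ near each of these sets, such that
\[
\cM(u^+)-\cM(\tilde u)=\ddiv(\chi^{2m}\rho\,\Id-R+Q)+\ddiv T^p+W^p.
\]
Moreover, $|\cE_+-\tilde\cE-E|\lesssim\varepsilon\delta$ and $|\partial_t(\cH_+^\times-\tilde\cH^\times)|\lesssim N^{-c}\kappa\mu_2\delta$.
\end{prop}
\begin{proof}
\textbf{Linear terms.} We use \eqref{mom}. We have $\cT_1P_1\in\sF(\omega A_1/\Lambda)=\sF(\varepsilon\delta)$. The terms $\cT_2P_2\in\sF(\kappa\mu_2A_2/\Lambda)$ and $w_2\otimes w_2\in\sF(A_2^2)$ are smaller.

\textbf{Quadratic term.} By Lemma \ref{pert} and $\vartheta^2\le\varepsilon$,
\[
w_1\otimes w_1=(y_1^2+2y_1z_1)\,\tilde\zeta\otimes\tilde\zeta+\sF(\varepsilon\delta).
\]
The product $y_1z_1$ is odd, and the zeroth harmonic of $y_1^2$ is $a^2+\omega^{-2}(\tilde D_1a)^2$. Lemma \ref{amp} and Proposition \ref{check}(ii) thus give
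\begin{equation}\label{quad}
w_1\otimes w_1=b^{2m}h^2\zeta\otimes\zeta+\sum_{0<|l|\le3}q_le^{il\theta}\,\tilde\zeta\otimes\tilde\zeta+\sF(\varepsilon\delta),\qquad q_l\in\sS_\kappa(\delta).
\end{equation}
By \eqref{phase}, the divergence of a term in the sum is $\tilde\zeta\cn(q_le^{il\theta}\tilde\zeta)=e^{il\theta}\sS_\kappa(\kappa\lambda\delta)$. By \eqref{nonstat} it equals $\ddiv\sF(\varepsilon\delta)+\sF(\varepsilon\delta)$. Summing over $I$ and using \eqref{dec} proves the identity.

\textbf{Energy.} We use \eqref{inv}. The terms $\curl\tilde u_j\cdot P_j$ and $|w_2|^2$ are $O(\varepsilon\delta)$. By \eqref{quad}, \eqref{nonstat}, \eqref{dec}, \eqref{Omean} and \eqref{rho},
\[
\av{|w_1|^2}=\av{3\chi^{2m}\rho-\tr R}+O(\varepsilon\delta)=E+O(\varepsilon\delta).
\]

\textbf{Cross-helicity.} Apply \eqref{mean} with $\tilde D_t$. In both regimes, a time derivative of a mean costs at most $\omega$ on $\sF$ and at most $\kappa\mu_1$ on $\sS_\kappa$. Since $\mu_1A_2\le\mu_2A_1$, the two linear terms in \eqref{inv} contribute $O(\omega\mu_2A_1/\Lambda)=O(\varepsilon\mu_2\delta)$.

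Next, $w_1\cdot w_2\in\sP(A_1A_2)+\sF(\varepsilon A_1A_2)$. By \eqref{nonstat} it lies, up to a divergence, in $\sS_\kappa(A_1A_2)+\sF(\varepsilon A_1A_2)$. Its contribution is therefore at most a constant times
\[
(\kappa\mu_1+\varepsilon\omega)A_1A_2\le2N^{-c}\omega A_1A_2=2N^{-c}\kappa\mu_2\delta.\qedhere
\]
\end{proof}

\section{Conclusion}

\subsection{Proof of the Iterative Proposition \ref{iter}}
Let $\sG'$ be the class of the frame
\[
\cY'=(D_1^+/\mu_1',\ D_2^+/\mu_2',\ \partial_1/\Lambda,\ \partial_2/\Lambda,\ \partial_3/\Lambda)=\kappa\,\cY_+ .
\]
We have $D_j^+=\tilde D_j+w_j\cn$ with $w_j\in\sF(A_j)$. By the last two chains of inequalities in Lemma \ref{par}, the fields of $\cY'$ are combinations of those of $\cZ$ with coefficients in $\sF(1)$. Hence $\sS_\kappa(A)\subset\sF(A)\subset\sG'(A)$ near each $\supp b_I$. Away from these sets $D_j^+=\tilde D_j$, and $\sS_\kappa(A)\subset\sG'(A)$ directly. Therefore, on all of $\T^3\times\R$,
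\begin{equation}\label{new}
u_j^+-u_j\in\sG'(\mu_j/\lambda),\qquad u_j^+\in\sG'(1),\qquad\DD u_j^+\in\sG'(\mu_j').
\end{equation}
The first inclusion gives \eqref{out2}, since $\partial_t=D_t^+-v^+\cn$.

\smallskip\noindent\textbf{The New Stress.} Put $p^+=p+\pi-\chi^{2m}\rho$, so that $\|p^+-p\|_0\lesssim\delta$. Propositions \ref{check} and \ref{nash} give
\[
\cM(u^+)+\nabla p^+=F+\ddiv T+W,\qquad T,W\in\sG'(\varepsilon\delta),
\]
with $T,W$ supported in $\{|x_3|\le2-3d\}$. Here $\av W=0$, because $\cM(u^+)-\cM(u)$ is a divergence by \eqref{mom}. By \eqref{new} we may apply Lemma \ref{antidiv} in the frame $\cY'$. It gives a symmetric $R^+$ with $\ddiv R^+=\ddiv T+W$ and
\[
R^+\in\sG'(\kappa\varepsilon\delta)=\sG'(\kappa^{-3}\delta_+),\qquad\supp R^+\subset\{|x_3|\le2-2d\}\subset\{|x_3|\le2-4d_+\}.
\]

\noindent\textbf{Absorbing the Constants.} If $f\in\sG'(A)$, then in the frame $\cY_+$ we have $|f|_n\le C(C/\kappa)^nn!^2A$. Take $\lambda$ so large that $\kappa\ge C^2$. Then
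\[
[\DD u_j^+]_{\cY_+}\le C\mu_j'\le\mu_{j,+},\qquad[R^+]_{\cY_+}\le\kappa^{-2}\delta_+\le\delta_+/\kappa_+,
\]
and $|u_j^+|_n\le n!^2$ for $n\ge1$. This proves \eqref{hypb} at frequency $\lambda_+$ and \eqref{out1}.

\smallskip\noindent\textbf{Invariants.} The total energy error is $O(\varepsilon\delta)=O(\kappa^{-4}\delta_+)$. The derivative of the change in cross-helicity is $O(N^{-c}\kappa\lambda^{6\sigma})=O(\lambda^{-3\sigma})$, since $N^{-c}=\lambda^{-10\sigma}$ and $\kappa\le\lambda^\sigma$. Together with Lemma \ref{deform}, this gives \eqref{out3}.

\smallskip\noindent\textbf{The Invariant Case.} On the slab, the constant field $D_2$ annihilates $u_j$, $R$, $\rho$, $\chi$, $\beta_I$, $\phi_I$, $\tau_I$ and $\nabla\psi_I$. It commutes with all the operations used above, and so it annihilates the potential $\Theta$ of each stage. Since $\DD u_2=0$ on the slab, $\cL_2\Theta=0$ in both stages. Hence $u_2^+=u_2$ by \eqref{P}, and $D_2R^+=0$ by Lemma \ref{antidiv}.\qed

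\subsection{Proof of the Main Theorem \ref{main} and of Corollary \ref{steady}}
Let $\lambda_0$ be large and $\lambda_{q+1}=(\lambda_q)_+$. A subscript $q$ marks the objects at frequency $\lambda_q$.

Choose a Gevrey embedding $\mathbf c=(\mathbf c_1,\mathbf c_2):\T\to\R^2$ with $\mathbf c'=(1,0)$ on $[-2,2]$. The field $(\mathbf c'(x_3),0)$ vanishes nowhere and is the curl of $(\mathbf c_2,-\mathbf c_1,0)$. Its helicity is a nonzero multiple of the area enclosed by $\mathbf c$. Choose also a nonzero Gevrey function $\chi_0$ supported in $(-1,1)$, and define periodic functions by
\[
\varphi(r)=K^{-1}\chi_0(r)\sin(Kr),\qquad V=\varphi',\qquad K=\lambda_0^{2\alpha+3\sigma}.
\]
Then $\av{V^2}\to\frac12\av{\chi_0^2}>0$ as $\lambda_0\to\infty$. We use three initial subsolutions, all with $p_0=0$.

\smallskip\noindent\textbf{First and Second Examples.} With $F=0$, and with $\iota=1$ and $\iota=0$ respectively, set
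\begin{gather*}
v_0=(2-\sin t)V(x_3)e_2,\qquad B_0=(\mathbf c'(x_3),0)+\iota V(x_3)e_2,\\
R_0=\mp\cos t\ \varphi(x_3)(e_2\otimes e_3+e_3\otimes e_2).
\end{gather*}
The upper sign is for the kinetic regime. All nonlinear terms vanish, so \eqref{sub} holds.

\smallskip\noindent\textbf{Third Example.} Let $\Upsilon$ be a periodic Gevrey function equal to $1$ on $[1,\pi-\frac1{10}]$ and to $0$ on $[\pi+\frac1{10},2\pi-1]$. Write $\Upsilon'=\Upsilon_{\rm in}+\Upsilon_{\rm out}$, with the summands supported in $|x_3|\le1$ and $|x_3-\pi|\le\frac1{10}$. In the magnetic regime set
\begin{gather*}
v_0=0,\qquad B_0=(0,\mathbf c_2'(x_1),\mathbf c_1'(x_1))+V(x_1)\Upsilon(x_3)e_2,\\
R_0=\varphi(x_1)\Upsilon_{\rm in}(x_3)(e_1\otimes e_2+e_2\otimes e_1),\qquad F=V(x_1)\Upsilon_{\rm out}(x_3)e_2.
\end{gather*}
Then $B_0\cn B_0=V\Upsilon'e_2=\ddiv R_0+F$.

\smallskip\noindent\textbf{The Initial Estimates.} In all three examples, $v_0$, $B_0$ and $1/|B_0|$ are bounded independently of $\lambda_0$, and $\av{B_0}=0$. The part of $B_0$ containing $V$ is the curl of a field of size $O(1/K)$. Hence $\cH\ne0$ for large $\lambda_0$.

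For the frame $(\partial_t,\nabla)/K$ we have $u_j\in\sG(1)$, $\DD u_j\in\sG(K)$ and $R_0\in\sG(1/K)$. Since $\lambda_0^{3\sigma}K=\mu_{2,0}$, Lemma \ref{calc}(c) transfers these bounds to the frame $\lambda_0^{3\sigma}\cY_0$. As $1/K=\lambda_0^{-3\sigma}\delta_0$, the assumptions \eqref{hyp} hold for large $\lambda_0$. We fix $M$, independently of $\lambda_0$, so that \eqref{hypa} holds with $M/2$ in place of $M$.

\smallskip\noindent\textbf{Convergence of the Scheme.} We apply Proposition \ref{iter} repeatedly. By \eqref{out1} and \eqref{out2}, assumption \eqref{hypa} persists, because $\sum_q\mu_{j,q}/\lambda_q$ is small. In the third example we take $E=\delta_q$.

In the first two examples we put $\cE_*=\cE_0+\delta_0$ and take $E=\cE_*-\cE_q-\delta_{q+1}$. By induction and \eqref{out3}, $|\cE_*-\cE_q-\delta_q|\le\delta_q/2$, so $\delta_q/4\le E\le2\delta_q$. It remains to bound the derivatives of $E$. Equation \eqref{sub} gives $\cE_q'=\mp2\av{\DD v_q:R_q}$. With the parameters of step $q$, identity \eqref{mean} and Lemma \ref{calc}(a) yield
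\[
|\partial_t^{n+1}\cE_q|\le Cn!^2\mu_v^{n+1}\delta/\kappa\qquad(n\ge0).
\]
Also $|\partial_t^{n+1}\cE_*|\le C2^n\le\mu_v^{n+1}\delta$, since $\mu_v\delta\ge\lambda^{6\sigma}$. Thus $[E]_\cY\le2\delta$, as required.

By interpolation in \eqref{out2}, the increments of $u_1$ and $u_2$ have $C^\gamma(\T^3\times\R)$ norms $O(\lambda_q^{\gamma-\alpha+2\eta})$ and $O(\lambda_q^{\gamma-1+2\alpha+2\eta})$, respectively. The pressures converge uniformly, and $R_q\to0$ uniformly. Reverse the sign of the pressure and of the force in the magnetic regime. The limit is then a weak solution of \eqref{MHD} with that force, and
\begin{equation}\label{reg}
u_1\in C^\gamma\ \text{ for }\gamma<\alpha-2\eta,\qquad u_2\in C^\gamma\ \text{ for }\gamma<1-2\alpha-2\eta .
\end{equation}
It satisfies $|B|\ge1/M$, $\av B=0$ and $\cH\ne0$. In the first two examples, $\cE=\cE_*=(2-\sin t)^2\av{V^2}+\text{const}$, which is strictly decreasing on $[0,1]$.

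\smallskip\noindent\textbf{The Case $s_\cE<1$, $s_\times<1$.} Let $\gamma_1\le\gamma_2$ be the two exponents in increasing order, so that $2\gamma_1+\gamma_2<1$. Choose the regime in which $u_1$ is the field with exponent $\gamma_1$. Choose $\alpha\in(\gamma_1,1/3)$ with $\gamma_2<1-2\alpha$, and then $\eta$ so small that \eqref{reg} covers $\gamma_1$ and $\gamma_2$. Use the first example. By \eqref{out3},
\[
\big|\partial_t\cH^\times+\av{V^2}\cos t\big|\le\sum_q\lambda_q^{-\sigma}.
\]
Hence $\cH^\times$ is strictly decreasing on $[0,1]$ if $\lambda_0$ is large.

\smallskip\noindent\textbf{The Case $s_\cE<1\le s_\times$.} Here $\gamma_v<\gamma_B$ and $\gamma_v<1/3$. Use the second example in the kinetic regime, with $\alpha-2\eta>\gamma_v$. It is invariant with $D_2=\partial_1$, so $B=B_0$ is smooth.

\smallskip\noindent\textbf{The Case $s_\times<1\le s_\cE$.} Here $\gamma_B<1/3$. Use the third example, with $\alpha-2\eta>\gamma_B$. It is invariant with $D_2=\partial_t$. In the limit $v=0$ and the magnetic field $B^*$ is steady. It solves $\ddiv(B^*\otimes B^*)+\nabla p^*=F$, and $(B^*,p^*)=(B_0,0)$ outside the slab. Therefore $\av{F\cdot B^*}=-\av{V^2}/4\pi$, and $u=-B^*$ proves Corollary \ref{steady}.

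It remains to replace the force by Alfv\'en waves. For $2\le x_3\le2\pi-2$ and $0\le t\le1$ set $\Upsilon_\pm=\frac12(\Upsilon(x_3+t)\pm\Upsilon(x_3-t))$ and
\[
v=V(x_1)\Upsilon_-e_2,\qquad B=(0,\mathbf c_2'(x_1),\mathbf c_1'(x_1))+V(x_1)\Upsilon_+e_2,\qquad p=0.
\]
Since $\mathbf c'=(1,0)$ on $\supp V$, the system \eqref{MHD} reduces to $\partial_t\Upsilon_\pm=\partial_3\Upsilon_\mp$, which holds. Since $\pi-\frac1{10}>3$, this solution equals $(0,B_0,0)$ near both boundary planes. It therefore joins with $(0,B^*,-p^*)$ on the slab to form an unforced weak solution on $\T^3\times[0,1]$.

Its velocity is smooth, and $B$ vanishes nowhere and has zero mean. The magnetic helicity is conserved \cite{KL}, and it is nonzero because $B=B^*$ at $t=0$. Finally,
\[
\cH^\times(t)=\frac{\av{V^2}}{8\pi}\int_2^{2\pi-2}\big(\Upsilon(r+t)^2-\Upsilon(r-t)^2\big)\,dr=-\frac{\av{V^2}}{4\pi}\,t .
\]
This completes the proof.\qed

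\section{Chart Construction}\label{s:chart}
The charts come from a quantitative Frobenius theorem, as in \cite{GS1}. We scale them to the frame, in the manner of \cite{NSW}, so that they extend a distance of order $1/\mu_B$ along the field lines.

\begin{proof}[Proof of Lemma \ref{charts}]
\textbf{The joint flow.} For $s\in(-1,1)^2$ let $\Gamma_s$ be the time-one map of $s_1D_1/\mu_1+s_2D_2/\mu_2$. It maps time slices to time slices. Let $J_s$ be its spatial Jacobian matrix. On $(-1,1)^2\times\T^3\times\R$ consider the closed frame $(\partial_{s_1},\partial_{s_2},\cY)$. By Lemma \ref{calc}(d), the coefficient in
\[
\partial_rJ_{rs}=\Big(\sum_js_j\DD u_j/\mu_j\Big)\circ\Gamma_{rs}\ J_{rs},\qquad0\le r\le1,
\]
lies in $\sG(1)$ for this frame, uniformly in $r$. Summing the Picard series with Lemma \ref{calc}(a) gives $J_s\in\sG(1)$ and $|J_s-\Id|\lesssim|s|$.

\textbf{One chart.} Fix $\bar z=(\bar x,\bar t)$ and put $\bar B=B(\bar z)$. For $y\in\bar B^\perp$ and $|(s,y)|<r_0$ define
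\[
(x,t)=\Gamma_s(\bar x+y/\lambda,\bar t),\qquad\Psi=y/\lambda+s_B\bar B/\mu_B,\qquad\tau=s_1/\mu_1,
\]
where $s_v,s_B$ are the $s_j$ belonging to $v,B$. Then $t=\bar t+s_v/\mu_v$. Since the flows commute, $\partial_{s_j}=D_j/\mu_j$ and $B(x,t)=J_sB(\bar x+y/\lambda,\bar t)$. At fixed $t$, the map $\Psi\mapsto x$ therefore has Jacobian matrix
\[
J_s\Big(\Id+\big(B(\bar x+y/\lambda,\bar t)-\bar B\big)\otimes\bar B/|\bar B|^2\Big).
\]
This matrix is Gevrey in $(s,y)$ and within $Cr_0$ of $\Id$. The domain of the map is convex, with diameter $O(r_0)$. For a small constant $r_0$ the map is thus injective. Hence $(s,y)$ are coordinates on an open set $U$. The inverse matrix $\DD\Psi$ is Gevrey in $(s,y)$ and within $c_0$ of $\Id$. The identities in (iii) are immediate.

Since $y/\lambda$ is the projection of $\Psi$ onto $\bar B^\perp$, $s_B=\mu_B\Psi\cdot\bar B/|\bar B|^2$ and $\mu_B\le\lambda$, the fields of $\cY$ have Gevrey coefficients in these coordinates. By Lemma \ref{calc}(c), every Gevrey function of $(s,y)$ lies in $\sS(1)$. This applies to $\DD\Psi$. It also applies to $\nabla\tau$, because $\tau$ is either $t-\bar t$ or $\Psi\cdot\bar B/|\bar B|^2$.

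\textbf{The covering.} Define the length of a tangent vector as the least Euclidean norm of a list of coefficients expressing it in $\cY$. This is a Riemannian metric. The coordinate fields $\partial_y$ are bounded combinations of the $\partial_i/\lambda$, as $J_s$ is bounded. So in every chart, lengths are comparable to Euclidean lengths in $(s,y)$, within a constant factor $C_1\ge1$.

Let $r=r_0/(20C_1^3)$, and take as centres $\bar z$ a maximal $r$-separated subset of $\supp\chi$. Let $\beta$ be a fixed nonnegative Gevrey function of $(s,y)$, equal to $1$ for $|(s,y)|\le C_1r$ and supported in $|(s,y)|\le2C_1r$. Then $\beta=1$ on the metric ball of radius $r$ about $\bar z$, which gives (i).

Any support that meets $\supp\beta$ lies in the ball of radius $6C_1^2r$, while $U$ contains the ball of radius $20C_1^2r$. The corresponding centres are $r/C_1$-separated in the chart, so their number is bounded. A spatial segment of Euclidean length $\ell$ has metric length at most $\lambda\ell$. This proves (ii).

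\textbf{The invariant case.} Each $U$ has Euclidean diameter $O(1/\mu_2)=o(d)$, so it lies in the slab. There the frame is invariant under the translations generated by $D_2$, and $(s_1,y)$ are coordinates on the quotient by these translations. For $D_2=\partial_t$ they give the chart at $s_2=0$. For $D_2=\partial_1$ they are Lagrangian coordinates of the planar field $(v^2,v^3)$.

We carry out the covering argument on the quotient, with $\beta$ a function of $(s_1,y)$. We replace $U$ by the union of its translates, and extend $\tau$ and $\Psi$ by the identities for $D_2\tau$ and $D_2\Psi$. The estimates persist by invariance.
\end{proof}

\section{Inverse Divergence}
The errors of the two stages are divergences of tensors that need not be symmetric. Because of angular momentum, they cannot in general be made symmetric cell by cell; compare \cite{IO}. We therefore use an operator with longer range. Its estimate uses kernels transported by the flow, as in the commutator estimates of \cite{IsettT}.

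\begin{lemma}[Inverse Divergence in a Slab]\label{antidiv}
Let $1\le1/d\le\mu_j\le\lambda$ be any numbers. Let $u_j$ be divergence free with $[D_1,D_2]=0$, and suppose that $u_j\in\sG(1)$ and $\DD u_j\in\sG(\mu_j)$ for the frame \eqref{frame}. Let $f=\ddiv T+W$, where $T,W\in\sG(A)$ are supported in $\{|x_3|\le l\}$, $l\le2$, and $\av W=0$. Then $f=\ddiv R$ for a symmetric
\[
R\in\sG\big((d^{-5}+\log\lambda)A\big)\quad\text{supported in }\{|x_3|\le l+d\}.
\]
If $f$ is independent of $t$ or of $x_1$, then so is $R$.
\end{lemma}
\begin{proof}
We extend all functions periodically to $\R^3$.

\textbf{Convolutions.} Let $k$ be Gevrey and supported in the open unit ball, and let $k_r=r^{-3}k(\cdot/r)$. We claim that $k_r*q\in\sG(A)$ for $q\in\sG(A)$, uniformly in $0<r\le1$.

Write $Y\in\cY$ as $Y^0\partial_t+\bar Y\cn$. Then $Y^0$ is constant, $\ddiv\bar Y=0$ and $\DD\bar Y\in\sG(1)$. Define the doubled field
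\[
\hat Y=Y^0\partial_t+\bar Y(x,t)\cn_x+\bar Y(x',t)\cn_{x'} .
\]
Integration by parts gives $Y\int\Phi\,dx'=\int\hat Y\Phi\,dx'$ for $\Phi(x,x',t)$ with compact support in $x'$. On $|x-x'|\le r$, the mean value theorem gives
\[
\Big|\hat Y_1\cdots\hat Y_n\hat Y\,\frac{x-x'}r\Big|\le\|\nabla Y_1\cdots Y_n\bar Y\|_0\le C^{n+1}n!^2 .
\]
The last bound follows from Lemma \ref{calc}(c), because $\nabla Y_i=(Y_i+(\DD\bar Y_i)^\top)\nabla$. By Lemma \ref{calc}(a),(b), the function $k_r(x-x')q(x',t)$ lies in $\sG(r^{-3}A)$ for the doubled frame. Integration in $x'$ proves the claim.

\textbf{Small scales.} Put $\mathcal Sw=\DD w+(\DD w)^\top-(\ddiv w)\Id$. In any dimension this tensor is symmetric and $\ddiv\mathcal Sw=\Delta w$. Let $G_r(x)=-\chi_1(x/r)/(4\pi|x|)$, where $\chi_1$ is a Gevrey cutoff in the unit ball that equals $1$ near $0$. Then $R_1=\mathcal S(G_d*f)$ satisfies $\ddiv R_1=f-k_d*f$ for a fixed kernel $k$ as above.

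Write $G_d=G_{r_*}+\sum_r(G_r-G_{r/2})$, with $r_*\le1/\lambda$ and at most $1+\log_2\lambda$ dyadic values of $r$. The first and second derivatives of $G_r-G_{r/2}$ are bounded multiples of kernels of the above type. Hence each summand contributes $\sG(A)$ to $R_1$. For the remaining term, we have $f\in\sG(\lambda A)$ and $\|\nabla G_{r_*}\|_{L^1}\lesssim1/\lambda$. Translations of length at most $1/\lambda$ preserve the class, by Lemma \ref{calc}(d). Thus $R_1\in\sG((1+\log\lambda)A)$.

\textbf{Large scales.} The remainder $q=k_d*f$ has zero mean and is supported in $\{|x_3|\le l+d\}$. To estimate it, move the divergence and all $x$-derivatives onto the kernel, and replace each $\partial_t$ by $D_t$ acting in $(x',t)$ under the integral. Since $u_j\in\sG(1)$ and $1/d\le\mu_j$, Lemma \ref{calc}(b) shows that, for fixed $x$, the function $x'\mapsto(\nabla^ik)((x-x')/d)$ lies in $\sG(C^ii!^2)$. Consequently
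\begin{equation}\label{low}
\|\partial_t^n\nabla^iq\|_0\le C^{n+i+1}(n+i)!^2\mu_v^nd^{-i}\,d^{-4}A .
\end{equation}
Let $\bar q(x_3,t)$ be the mean of $q$ over $(x_1,x_2)$, and let $q_*=\int_{-\pi}^{x_3}\bar q$. Since $\av q=0$, the function $q_*$ is supported in $\{|x_3|\le l+d\}$. With $a,b\in\{1,2\}$, and a subscript $h$ for operators in $(x_1,x_2)$, define
\begin{gather*}
R_2^{33}=q_*^3,\qquad R_2^{a3}=R_2^{3a}=q_*^a+\partial_a\Delta_h^{-1}(q^3-\bar q^3),\\
(R_2^{ab})=\mathcal S_h\Delta_h^{-1}\big(q^a-\partial_3R_2^{a3}\big)_{a=1,2}.
\end{gather*}
The last argument has zero horizontal mean, and $\ddiv R_2=q$. The operator $\nabla_h\Delta_h^{-1}$ is a convolution with an integrable kernel on $\T^2$. So $R_2$ satisfies \eqref{low} with $d^{-5}$ in place of $d^{-4}$. In other words, it is $d^{-5}A$ times a Gevrey function of $(\mu_vt,x/d)$. By Lemma \ref{calc}(b), $R_2\in\sG(d^{-5}A)$.

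The tensor $R=R_1+R_2$ has the required support, and its construction commutes with translations in $t$ and $x_1$.
\end{proof}

\appendix
\section{Tools from Differential Geometry}
The following is an integrated form of the Lagrangian Perturbation Lemma of \cite{GS1}. For vector fields $\Theta$ and $P$, put $\hat P^{ik}=\epsilon_{ikl}P^l$ and
\[
\cL_j\Theta=D_j\Theta+(\DD u_j)^\top\Theta,\qquad(\cT_jP)^{ik}=D_j\hat P^{ik}-\hat P^{il}\partial_lu_j^k+\hat P^{lk}\partial_lu_j^i .
\]
Since $\ddiv u_j=0$, direct differentiation gives
\begin{equation}\label{lie}
\begin{aligned}
D_j\xi-\xi\cn u_j&=\curl\cL_j\Theta&&\text{for }\xi=\curl\Theta,\\
D_jw+w\cn u_j&=\ddiv\cT_jP&&\text{for }w=\curl P,\\
\cL_j(H\nabla\psi)&=(D_jH)\nabla\psi+H\nabla D_j\psi .
\end{aligned}
\end{equation}

\begin{lemma}[Lagrangian Perturbation]\label{deform}
Let $u_j$ be smooth and divergence free, with $[D_1,D_2]=0$ and $\av B=0$. Let $\Theta$ be smooth, and let $X_s$ be the flow of $\xi=\curl\Theta$ at each fixed time. Then the space-time push-forwards $(X_1)_*D_j$ commute and equal $D_j+w_j\cn$, where
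\begin{equation}\label{P}
w_j=\curl P_j,\qquad P_j=\int_0^1(\DD X_{-s})^\top(\cL_j\Theta)\circ X_{-s}\,ds,\qquad\supp P_j\subset\supp\Theta .
\end{equation}
The mean and the helicity of the magnetic field do not change, and
\begin{gather}
\cM(u+w)-\cM(u)=\ddiv\big(\cT_1P_1+w_1\otimes w_1-\cT_2P_2-w_2\otimes w_2\big),\label{mom}\\
\av{(u_i+w_i)\cdot(u_j+w_j)-u_i\cdot u_j}=\av{\curl u_i\cdot P_j+\curl u_j\cdot P_i+w_i\cdot w_j}.\label{inv}
\end{gather}
If $\Theta=H\nabla\psi$ with $D_j\psi$ constant, then $P_j=\big(\int_0^1(D_jH)\circ X_{-s}\,ds\big)\nabla\psi$.
\end{lemma}
\begin{proof}
Push-forward preserves brackets, and $\partial_s(X_s)_*D_j=(X_s)_*[D_j,\xi\cn]$. The bracket is the spatial field $\curl\cL_j\Theta$. A volume-preserving map pushes the curl of a $1$-form forward to the curl of the pushed-forward $1$-form. This gives \eqref{P}.

The field $B_s=(X_s)_*B$ satisfies $\partial_sB_s=\curl(\xi\times B_s)$. Its mean is therefore constant, and its helicity has derivative $2\av{B_s\cdot(\xi\times B_s)}=0$. Identity \eqref{mom} follows from \eqref{lie}, and \eqref{inv} from an integration by parts. In the last case $\xi=\nabla H\times\nabla\psi$, so $\psi\circ X_s=\psi$, and \eqref{P} reduces to the stated formula.
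\end{proof}

\section{Tools from Analysis}
The next lemma is the standard Gevrey calculus, written for vector fields that need not commute. A frame is \emph{closed} if the bracket of any two of its fields is a combination of its fields with coefficients in $\sG(1)$.

\begin{lemma}[Gevrey Calculus]\label{calc}
Let $\cY$ be a frame of bounded length and let $\sG=\sG_\cY$.
\begin{enumerate}
\item[(a)] $[ff']_\cY\le3[f]_\cY[f']_\cY$. Moreover, $\sG(A)\sG(A')\subset\sG(AA')$, and each $Y\in\cY$ preserves $\sG(A)$.
\item[(b)] If $f$ is scalar- or vector-valued, $Yf\in\sG(1)$ for all $Y\in\cY$, and $\Phi$ is Gevrey near the range of $f$, then $\Phi(f)\in\sG(1)$.
\item[(c)] Let $L_i=\sum_Yc_{i,Y}Y+c_i$, with scalar or matrix coefficients uniformly in $\sG(1)$. Then $\|L_1\cdots L_kf\|_0\le C^{k+1}k!^2A$ for $f\in\sG(A)$. In particular, $\sG_\cY(A)\subset\sG_{\cY'}(A)$ if the fields of $\cY'$ are combinations of those of $\cY$ with coefficients in $\sG_\cY(1)$.
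\item[(d)] Let $\cY$ be closed, and let $X_s$ be the flow of $\xi=\sum_Yc_YY$, where $c_Y\in\sG(\vartheta)$ for some $\vartheta\le1$. For $f\in\sG(A)$, uniformly in $|s|\le1$ and at points whose trajectories stay in the domain,
\[
f\circ X_s\in\sG(A),\qquad f\circ X_s-f\in\sG(\vartheta A),\qquad f\circ X_s-f-s\,\xi f\in\sG(\vartheta^2A).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Throughout, $C\ge1$ is a constant for which the hypotheses hold.

(a) The Leibniz rule gives $|ff'|_n\le\sum_l\binom nl|f|_l|f'|_{n-l}$, and $\sum_l\binom nl^{-1}\le3$. Applying this to $\cY/C$ gives the product rule for $\sG$. The last claim follows from $(n+1)!^2\le4^nn!^2$.

(b) The Fa\`a di Bruno formula holds for an ordered product of derivations, with the order kept within each block. Hence, for $n\ge1$,
\[
|\Phi(f)|_n\le C_1^{n}\sum_{k=1}^n\frac{k!^2}{k!}\sum_{\substack{n_1+\dots+n_k=n\\ n_i\ge1}}\frac{n!}{\prod_in_i!}\prod_in_i!^2\le(2C_1)^nn!^2 .
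\]
We used that $k!\prod_in_i!\le n!$ and that $n$ has $2^{n-1}$ compositions.

(c) We show by induction on $k$ that
\[
|L_1\cdots L_kf|_n\le CA\,C_1^k(2C)^{n+k}(n+k)!^2\quad\text{for all }n,
\]
with $C_1=2C(\#\cY+1)$. For $f'=L_2\cdots L_kf$, the Leibniz rule gives
\[
|L_1f'|_n\le\sum_{l=0}^n\binom nlC^{l+1}l!^2\big(\#\cY\,|f'|_{n-l+1}+|f'|_{n-l}\big).
\]
Insert the induction hypothesis, use $\binom nll!^2(n-l+k)!^2\le(n+k)!^2$, and sum the geometric series $\sum_l2^{-l}$.

(d) Take $s\ge0$; the other sign is the same. The function $f_s=f\circ X_s$ solves $\partial_sf_s=\xi f_s$. Therefore
\[
(\partial_s-\xi)Y_1\cdots Y_nf_s=\sum_{i=1}^nY_1\cdots Y_{i-1}[Y_i,\xi]Y_{i+1}\cdots Y_nf_s .
\]
Since the frame is closed, $[Y_i,\xi]$ is a combination of its fields with coefficients in $\sG(1)$. Fix a point $z$, and let $M_n(s)$ be the maximum of $|Y_1\cdots Y_nf_s|$ at $X_{-s}(z)$ over all choices of the $Y_i$. Use the Leibniz rule and $\sum_{i=1}^n\binom{i-1}l=\binom n{l+1}$. After enlarging $C$, we obtain
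\[
M_n(s)\le M_n(0)+\int_0^s\sum_{l=0}^{n-1}\binom n{l+1}C^{l+1}l!^2M_{n-l}(s')\,ds' .
\]
Since $\binom n{l+1}l!^2(n-l)!^2\le n\cdot n!^2$, the functions $CA\,n!^2(2Ce^{2Cs})^n$ satisfy the reverse inequality. By Gr\"onwall's lemma and induction on $n$, they bound $M_n(s)$. This proves the first inclusion. The other two follow by applying it to $\xi f\in\sG(\vartheta A)$ and $\xi^2f\in\sG(\vartheta^2A)$ in Taylor's formula in $s$.
\end{proof}

\end{document}
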